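\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\lda}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{The optimal flatness order for the asymptotics of solutions to the Yamabe equation on an asymptotically flat end}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how flat an asymptotically flat metric must be in order that every positive solution of the Yamabe equation be asymptotic at infinity to a multiple of $|x|^{2-n}$ or to a Fowler solution. For $3\le n\le 29$, flatness of order $\frac{n-2}{4}$ suffices. This is half of the order required by Han, Xiong and Zhang for $n\le 24$. In every dimension the conclusion fails if this decay is weakened by any factor tending to infinity.

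For $n\ge 30$, where a growth condition on the solution is known to be necessary, we find the optimal flatness order for each polynomial growth rate and decide all endpoint cases. For bounded solutions the optimal order is $\frac{n-14}{2}$ if $30\le n\le 51$, and $\frac{n-10}{2}$ if $n\ge 52$.
\end{abstract}

\section{Introduction}

Let $g$ be a Riemannian metric in dimension $n\ge3$, with scalar curvature $R_g$ and conformal Laplacian $L_g=\Delta_g-c(n)R_g$, $c(n)=\frac{n-2}{4(n-1)}$. The conformal metric $u^{\frac4{n-2}}g$ has scalar curvature $4n(n-1)$ exactly when $u$ solves the Yamabe equation
\be\label{eq:Y}
-L_gu=n(n-2)u^{\frac{n+2}{n-2}},\qquad u>0 .
\ee

For the Euclidean metric, Caffarelli--Gidas--Spruck \cite{CGS} found all solutions of \eqref{eq:Y} in $\R^n\setminus\{0\}$. Those which extend across the origin are the \emph{bubbles} $\big(\frac{\lda}{\lda^2+|x-\xi|^2}\big)^{\frac{n-2}2}$. The others are the \emph{Fowler solutions} $u_0(|x|)=|x|^{-\frac{n-2}2}\psi(\ln|x|)$, where $\psi$ is a positive periodic, possibly constant, solution of
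\[
\psi''-\tfrac{(n-2)^2}4\psi+n(n-2)\psi^{\frac{n+2}{n-2}}=0 .
\]
They also proved that a solution in a punctured ball is asymptotic to a Fowler solution unless the singularity is removable; see also Korevaar--Mazzeo--Pacard--Schoen \cite{KMPS}. For metrics which are smooth across the puncture, this was extended by Marques \cite{M} to $n\le5$, by Xiong--Zhang \cite{XZ} to $n=6$, and recently by Han--Jiang--Wang--Xiong--Zhang \cite{I} to $n\le29$. The last authors gave counterexamples for all $n\ge30$ in \cite{II}.

We study \eqref{eq:Y} in $\R^n\setminus B_1$ for a smooth metric which is asymptotically flat of order $\tau>0$:
\be\label{eq:AF}
|\nabla^m(g_{ij}(x)-\delta_{ij})|\le C|x|^{-\tau-m}\qquad\mbox{for } |x|\ge1,\quad 0\le m\le\tfrac{n+10}4 .
\ee
Such a metric does not in general compactify smoothly, so the results just quoted do not apply. The question is whether, as $x\to\infty$,
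\be\label{eq:alt}
u(x)=A|x|^{2-n}\big(1+O(|x|^{-\alpha})\big)\qquad\mbox{or}\qquad u(x)=u_0(|x|)\big(1+O(|x|^{-\alpha})\big)
\ee
for some $\alpha>0$ and some constant $A>0$ or Fowler solution $u_0$. Han--Xiong--Zhang \cite{HXZ} proved this for $\tau\ge\frac{n-2}2$, with $n+2$ derivatives in \eqref{eq:AF}, provided that $n\le24$ or $u$ is bounded. We find the exact range of $\tau$.

\begin{thm}\label{thm:1}
Let $3\le n\le29$, and let $g$ satisfy \eqref{eq:AF} with $\tau\ge\frac{n-2}4$. Then every solution of \eqref{eq:Y} in $\R^n\setminus B_1$ satisfies \eqref{eq:alt}.
\end{thm}

For $n\ge30$ and $\gamma\ge0$, put
\[
\tau_*(n,\gamma)=\frac{n-2}4+\Big(\frac12-\frac{2\kappa}{n-2}\Big)\gamma,\qquad
\kappa=\begin{cases}6,&30\le n\le51,\\ 4,&n\ge52.\end{cases}
\]
We also put $\tau_*(n,0)=\frac{n-2}4$ for $n\le 29$.

\begin{thm}\label{thm:2}
Let $n\ge30$ and $\gamma\ge0$, and let $g$ satisfy \eqref{eq:AF}, where
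\be\label{eq:range}
\tau>\tau_*(n,\gamma),\qquad\mbox{or}\qquad \tau=\tau_*(n,\gamma)\ \mbox{ and }\ \gamma\le\tfrac{n-2}2 .
\ee
Then every solution of \eqref{eq:Y} in $\R^n\setminus B_1$ with $u(x)=O(|x|^{\gamma-\frac{n-2}2})$ satisfies \eqref{eq:alt}.
\end{thm}

Bounded solutions correspond to $\gamma=\frac{n-2}2$, and then \eqref{eq:range} reads $\tau\ge\frac{n-2}2-\kappa$. The next theorem shows that the conclusion fails for every value of $\tau$ not covered above.

\begin{thm}\label{thm:3}
Let $n\ge3$ and $\gamma=0$, or let $n\ge30$ and $\gamma>0$. Let $\omega:[1,\infty)\to[1,\infty)$ be any function tending to infinity at infinity. There are a smooth metric $g$ on $\R^n\setminus B_1$ with
\[
|\nabla^m(g_{ij}(x)-\delta_{ij})|\le C_m\,\omega(|x|)\,|x|^{-\tau_*(n,\gamma)-m}\qquad\mbox{for all }m\ge0
\]
and a solution $u$ of \eqref{eq:Y} such that
\[
0=\liminf_{x\to\infty}|x|^{\frac{n-2}2-\gamma}u(x)<\limsup_{x\to\infty}|x|^{\frac{n-2}2-\gamma}u(x)<\infty .
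\]
In particular, \eqref{eq:alt} fails. If $\gamma>\frac{n-2}2$, the same is true with $\omega\equiv1$.
\end{thm}

Theorems \ref{thm:1} and \ref{thm:2} come from a result on isolated singularities. Let $g$ be a continuous Riemannian metric in $B_1$, smooth away from $0$, with $g_{ij}(0)=\delta_{ij}$. Let $u$ solve \eqref{eq:Y} in $B_1\setminus\{0\}$. We consider two hypotheses, in which $0\le m\le\frac{n+10}4$.
\begin{itemize}
\item[(H1)] $3\le n\le29$ and $|\nabla^mg_{ij}(x)|\le C\big(1+|x|^{\frac{n-2}4-m}\big)$.
\item[(H2)] $n\ge30$, $|\nabla^m(g_{ij}(x)-\delta_{ij})|\le C|x|^{\tau-m}$, and $u(x)=O(|x|^{-\frac{n-2}2-\gamma})$ as $x\to0$, where $\gamma\ge0$ and \eqref{eq:range} holds.
\end{itemize}

\begin{thm}\label{thm:4}
Assume {\rm(H1)} or {\rm(H2)}. Then either $0$ is removable, in the sense that $u$ extends to a positive H\"older continuous weak solution, or there are $\alpha>0$ and a Fowler solution $u_0$ such that $u(x)=u_0(|x|)(1+O(|x|^\alpha))$ as $x\to0$.
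\end{thm}

Hypothesis (H1) allows any smooth metric plus a singular perturbation of order $\frac{n-2}4$. Hence Theorem \ref{thm:4} also contains the alternative proved in \cite{M,XZ,I}. If $\tau>1$, a solution with a removable singularity is $C^1$ by elliptic regularity, and one may take $\alpha=1$ in the first case of \eqref{eq:alt}.

For the equation $-\Delta u=Ku^{\frac{n+2}{n-2}}$, Chen--Lin \cite{CL} identified $\frac{n-2}2$ as the critical flatness order of $K$. The order is halved for metrics because the round sphere is a critical point of the Yamabe functional, so that a perturbation of the metric acts on a bubble only at second order. A bubble of scale $\lda$ centered at the singularity feels a force of size $\lda^{2\tau}$ from the metric. It feels a force of size at least $\lda^{\frac{n-2}2}$ from the rest of the solution.

Both the upper and the lower bound on $u$ will be derived from one Harnack type inequality, Proposition \ref{prop:H}. Its proof uses the convexity of the nonlinearity and a test function built from the dilation Jacobi field. This device was introduced in \cite{I}, in place of moving spheres, to prove the upper bound for smooth metrics. We carry it out for metrics of class $W^{2,q}$, and we allow the singular point to lie inside the bubble. The latter feature gives the lower bound at the endpoint $\tau=\frac{n-2}4$, when combined with an analysis of spherical averages in the spirit of \cite{CL,M,HXZ}.

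The quadratic form which measures the force of the metric is that of Khuri--Marques--Schoen \cite{KMS}; see also Ambrosetti--Malchiodi \cite{AM} and Brendle \cite{B}. Its positivity was proved in \cite{KMS} for $n\le24$, and in \cite{I} on jets of degree at most six for $n\le29$. The ranges $30\le n\le51$ and $n\ge52$ also govern the vanishing order of the Weyl tensor at blow up points; see Gong--Li--Matos \cite{GLM}. We include a direct computation of the signs that we need.

Our examples are obtained by inserting one bubble at a time, as in \cite{II}. For $\gamma>0$ we use tensors of the kind introduced by Brendle \cite{B} and Brendle--Marques \cite{BM}. For $\gamma=0$ the bubbles form a tower, which is held in place by perturbations supported in annuli.

In Section \ref{sec:2} we state the Harnack type inequality and deduce the upper bound. Section \ref{sec:3} sets up the analysis near a bubble, and Section \ref{sec:4} proves the inequality. The lower bound and Theorem \ref{thm:4} are proved in Section \ref{sec:5}, and Theorem \ref{thm:3} in Section \ref{sec:6}. The computation of the quadratic form is postponed to Section \ref{sec:7}.

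\section{Reduction to the punctured ball and the upper bound}\label{sec:2}

Throughout the paper,
\[
a=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad f(s)=n(n-2)s_+^p,\qquad U(y)=(1+|y|^2)^{-a}.
\]
We write $A\asymp B$ if $A/B$ lies between two positive constants. We fix $q\in(\frac n2,\frac{4n}7)$. The conjugate exponents of $q$ and $p$ satisfy $q'<\frac n{n-2}$ and $p'=\frac{n+2}4<\frac n2$.

Let $O(x)=\mathrm{Id}-2xx^T/|x|^2$. The Kelvin transform
\[
(g,u)\longmapsto\big(O(x)g(x/|x|^2)O(x),\ |x|^{2-n}u(x/|x|^2)\big)
\]
preserves \eqref{eq:Y}, the quantity $|x|^au$ and the family of Fowler solutions. It exchanges flatness of order $\tau$ at infinity with flatness of order $\tau$ at $0$. Therefore Theorems \ref{thm:1} and \ref{thm:2} follow from Theorem \ref{thm:4}.

Until the end of Section \ref{sec:5} we assume (H1) or (H2). In both cases
\be\label{eq:quarter}
|\nabla^m(g_{ij}-\delta_{ij})|\le C|x|^{\frac14-m}\qquad\mbox{for }0\le m\le3,
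\ee
so that $g\in W^{2,q}$ and $R_g\in L^q$ near $0$.

\begin{lem}\label{lem:super}
There is $\rho_0>0$ with the following properties.
\begin{itemize}
\item[(i)] $u\in L^p(B_{\rho_0})$, and $-\int uL_g\psi\,dv_g=\int f(u)\psi\,dv_g$ for all $\psi\in W^{2,q}$ with compact support in $B_{\rho_0}$.
\item[(ii)] $\inf_{B_{\rho_0}}u>0$, and $\big(\fint_{B_{2s}(x)}u^{q'}\big)^{1/q'}\le C\inf_{B_s(x)}u$ whenever $B_{4s}(x)\subset B_{\rho_0}$.
\item[(iii)] If $\int_{B_{\rho_0}}|x|^{2-n}u^p=\infty$, then $u(x)\to\infty$ as $x\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Test the equation with $\zeta(x/s)^l$, where $\zeta$ is a cutoff function of an annulus and $l\ge2p'$. By \eqref{eq:quarter} and H\"older's inequality, $\int_{B_{2s}\setminus B_s}u^p\le Cs^{n-2p'}=Cs^a$. Hence $u\in L^p$. Let $\chi_s$ be a standard cutoff function of $B_s$. If $\psi\in W^{2,q}\subset L^\infty\cap W^{1,n}$, then $\|L_g(\chi_s\psi)\|_{L^{p'}}\to0$ as $s\to0$, because $p'<\frac n2$. Testing with $(1-\chi_s)\psi$ gives (i).

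For small $\rho_0$, the operator $-L_g$ is coercive on $H^1_0(B_{2\rho_0})$, and $L_g\varphi=0$ has a positive continuous solution in $\bar B_{2\rho_0}$. Away from $0$,
\[
-\dv_g\big(\varphi^2\nabla_g(u/\varphi)\big)=\varphi f(u)\ge0 .
\]
Since a point has zero capacity, the truncations $\min\{u/\varphi,M\}$ are weak supersolutions in the whole ball. The minimum principle and the weak Harnack inequality \cite[Theorem 8.18]{GT} give (ii). Comparison with Green potentials and the lower bound for the Green function in \cite{LSW} give $u(x)\ge c\int_{B_{\rho_0}}|x-y|^{2-n}u(y)^p\,dy$ in $B_{\rho_0}$. Now (iii) follows from Fatou's lemma.
\end{proof}

The following inequality is proved in Section \ref{sec:4}.

\begin{prop}\label{prop:H}
Let $0\ne x_k\to0$, $\rho_k\to0$ and $\lda_k/\rho_k\to0$. Suppose that
\[
u_k(y):=\lda_k^au(x_k+\lda_ky)\to U(y)\qquad\mbox{in }L^1_{loc}(\R^n).
\]
Put
\[
\va_k=\begin{cases}\lda_k^{a/2}\min\{1,\lda_k/|x_k|\}^{1/8}&\mbox{under {\rm(H1)}},\\[1mm]
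\lda_k^{\kappa}(|x_k|+\lda_k)^{\tau-\kappa}+\lda_k^{3a/4}&\mbox{under {\rm(H2)}}.\end{cases}
\]
Then for each $M\ge1$ there is $C$ such that, for all large $k$,
\be\label{eq:H}
\lda_k^a\inf_{B_{\rho_k}(x_k)}u\le C\Big(\Big(\frac{\lda_k}{\rho_k}\Big)^{n-2}+\va_k^2+\int_{B_3\cap\{u_k>M\}}u_k^p\Big).
\ee
\end{prop}

\begin{thm}\label{thm:upper}
Under {\rm(H1)} or {\rm(H2)}, we have $\limsup_{x\to0}|x|^au(x)<\infty$.
\end{thm}

\begin{proof}
Suppose that $\bar x_k\to0$ and $|\bar x_k|^au(\bar x_k)\to\infty$. Rescale $u$ to height one at a maximum point of $(|\bar x_k|/2-|x-\bar x_k|)_+^a\,u(x)$. The rescaled solutions are bounded on compact sets. A subsequence converges to an entire solution of the flat equation, which is a bubble by \cite{CGS}. Adjusting the centers and scales, we obtain $x_k\to0$ and $\lda_k=o(|x_k|)$ such that $u_k\to U$ in $C^2_{loc}(\R^n)$.

Apply \eqref{eq:H} with $\rho_k=\lda_k^{1/4}$ and $M=2$. The integral vanishes, and so
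\be\label{eq:up1}
\inf_{B_{\rho_k}(x_k)}u\le C\lda_k^{-a}\va_k^2+o(1).
\ee
Under (H1) the right side tends to $0$, contrary to Lemma \ref{lem:super}(ii).

Under (H2), the growth condition gives $\lda_k\ge c|x_k|^{1+\gamma/a}$. Since $2\kappa<a$,
\[
\lda_k^{-a}\va_k^2\le C\lda_k^{2\kappa-a}|x_k|^{2\tau-2\kappa}+o(1)\le C|x_k|^{2(\tau-\tau_*(n,\gamma))}+o(1).
\]
If $\tau>\tau_*(n,\gamma)$, we reach the same contradiction. In the remaining case the right side of \eqref{eq:up1} is bounded and $\gamma\le a$. Then $\lda_k\ge c|x_k|^2$, and hence
\[
\int_{B_{\lda_k}(x_k)}|x|^{2-n}u^p\ge c\lda_k^a|x_k|^{-2a}\ge c\qquad\mbox{for all large }k.
\]
By Lemma \ref{lem:super}(iii), the left side of \eqref{eq:up1} tends to infinity, a contradiction.
\end{proof}

\section{Analysis near a bubble}\label{sec:3}

\subsection{The linearized operator}

Let $\cL=-\Delta-f'(U)$. Its finite energy kernel is spanned by
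\[
Z_0=-aU-y\cdot\nabla U=a\frac{|y|^2-1}{|y|^2+1}U,\qquad Z_i=\pa_iU\quad(1\le i\le n);
\]
see \cite{BE}. Fix a radial cutoff function $\zeta\ge0$ supported in $B_1$. Let $\zeta_i$ be the constant multiple of $\zeta Z_i$ for which $\int\zeta_iZ_j=\delta_{ij}$.

Let $A_0=B_2$ and $A_j=B_{2^{j+1}}\setminus\bar B_{2^{j-1}}$ for $j\ge1$. Put $[F]_{m,j}=\|F(2^j\cdot)\|_{W^{m,q}(2^{-j}A_j)}$. We use the Banach spaces with norms
\[
\|F\|_{X_\beta}=\sup_j2^{-j\beta}[F]_{2,j},\qquad \|F\|_{Y_\beta}=\sup_j2^{-j\beta}[F]_{0,j},\qquad\|F\|_Y=\sum_j2^{jn}[F]_{0,j}.
\]
Since $q>\frac n2$, we have $|F(y)|\le C\|F\|_{X_\beta}(1+|y|)^\beta$.

\begin{lem}\label{lem:lin}
Let $(\mathcal X,\mathcal Y)$ be $(X_{2-n},Y)$, or $(X_{\beta+2-n},Y_{\beta-n})$ with $0<\beta<n-2$. Suppose $F\in\mathcal Y$ and $\int FZ_i=0$ for $0\le i\le n$. Then there is a unique $\psi\in\mathcal X$ with $\cL\psi=F$ and $\int\psi\zeta_i=0$ for all $i$, and $\|\psi\|_{\mathcal X}\le C\|F\|_{\mathcal Y}$.
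\end{lem}

\begin{proof}
Splitting the Newtonian potential over the sets $A_j$ and using interior $W^{2,q}$ estimates, one sees that $\Delta:\mathcal X\to\mathcal Y$ is an isomorphism. Multiplication by $f'(U)=O(|y|^{-4})$ is compact from $\mathcal X$ to $\mathcal Y$. Hence $\cL$ has index zero. By iterating the potential estimate, every element of its kernel lies in $X_{2-n}$, so it has finite energy and is a combination of the $Z_i$. The range is orthogonal to the $Z_i$ by integration by parts, and it has codimension $n+1$.
\end{proof}

\subsection{The quadratic form}

Let $h$ be a symmetric trace-free matrix function. Then $\det e^h=1$, so $L_{e^h}$ is symmetric with respect to Lebesgue measure. On a ball or an annulus, $W^{2,q}$ is an algebra embedded in $L^\infty\cap W^{1,2q}$. Thus $L_{e^h}:W^{2,q}\to L^q$ depends analytically on $h\in W^{2,q}$, and for small $h$
\be\label{eq:exp}
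L_{e^h}=\Delta+L_1(h)+L_2(h)+O(\|h\|_{W^{2,q}}^3).
\ee
Using the formula $R_g=-\pa_i\pa_jg^{ij}+g^{ij}\Gamma^k_{il}\Gamma^l_{jk}$, valid when $\det g=1$, we find
\begin{align*}
L_1(h)\psi&=-\pa_i(h_{ij}\pa_j\psi)-c(n)(\pa_i\pa_jh_{ij})\psi,\\
L_2(h)\psi&=\tfrac12\pa_i(h_{il}h_{lj}\pa_j\psi)-c(n)R_2(h)\psi,\\
R_2(h)&=-\pa_i(h_{ij}\pa_lh_{jl})+\tfrac12|\dv h|^2-\tfrac14|\nabla h|^2 .
\end{align*}

Let $h\in X_\beta$ with $0<\beta<n-2$. For every bubble $\tilde U$, the matrix $\pa_i\tilde U\pa_j\tilde U-c(n)\pa_i\pa_j(\tilde U^2)$ is a multiple of the identity. Hence $\int\tilde UL_1(h)\tilde U=0$. Differentiating in the parameters of the bubble gives $\int Z_iL_1(h)U=0$. By Lemma \ref{lem:lin} there is a function $\phi_h$, independent of $\beta$, such that
\be\label{eq:phi}
\cL\phi_h=L_1(h)U,\qquad\int\phi_h\zeta_i=0,\qquad\|\phi_h\|_{X_{\beta+2-n}}\le C\|h\|_{X_\beta}.
\ee
Fix $\sigma=\frac{3a}4$, and define
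\[
\cE_2(h)=L_2(h)U+L_1(h)\phi_h+\tfrac12f''(U)\phi_h^2,\qquad I(h)=\int_{\R^n}\cE_2(h)Z_0 .
\]
We have $\|\cE_2(h)\|_{Y_{2\sigma-n}}\le C\|h\|^2_{X_\sigma}$ and $2\sigma<n-2$. Therefore $I$ is a continuous quadratic form on the trace-free tensors in $X_\sigma$.

Let $\cV_k$ be the space of symmetric trace-free matrices $H(y)$ whose entries are homogeneous polynomials of degree $k$ and which satisfy $H(y)y=0$. Put
\[
\cV_{\le d}=\bigoplus_{2\le k\le d}\cV_k,\qquad d=\begin{cases}\lfloor\frac{n-2}4\rfloor,&n\le29,\\ \kappa-1,&n\ge30.\end{cases}
\]
Thus $d\le a/2$, and $\cV_{\le d}=\{0\}$ if $n\le9$. The next statement is proved in Section \ref{sec:7}.

\begin{prop}\label{prop:form}
The form $I$ is positive definite on $\cV_{\le d}$. If $n\ge30$ and $0\ne E\in\cV_2$, there is a polynomial $P$ of degree at most $\frac\kappa2-1$ such that $I(P(|y|^2)E)<0$.
\end{prop}

\subsection{A normal form for the metric}

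\begin{lem}\label{lem:normal}
In the setting of Proposition \ref{prop:H}, let $R_k=\rho_k/\lda_k$. For large $k$ there are trace-free tensors $h_k$ on $\R^n$, polynomials $H_k\in\cV_{\le d}$ and functions $v_k$ on $B_{2R_k}$ with the following properties.
\begin{itemize}
\item[(i)] $v_k=(1+o(1))\,u_k\circ T_k$ for diffeomorphisms $T_k$ with $T_k(0)\to0$ and $\nabla T_k\to\mathrm{Id}$, uniformly on $B_{2R_k}$.
\item[(ii)] $-\int v_kL_{e^{h_k}}\psi=\int f(v_k)\psi$ for all $\psi\in W^{2,q}$ with compact support in $B_{2R_k}$.
\item[(iii)] $\|h_k\|_{X_{1/4}}\le C\lda_k^{1/4}$ and $\|h_k-H_k\|_{X_\sigma}\le C\va_k+o(1)\|H_k\|_{X_\sigma}$.
\item[(iv)] $\int(v_k-U)\zeta_i=0$ for $0\le i\le n$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite[Theorem 5.1]{LP}, a smooth metric has a conformal multiple whose determinant in normal coordinates $z$ at a given point is $1+O(|z|^{d+1})$. Apply this at $x_k$ to the Taylor polynomial of degree $d$ of $g$, using the frame $g(x_k)^{-1/2}$. Let $\Psi$ be the Taylor polynomial of degree $d+1$ of the coordinate map.

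The construction consists of finitely many algebraic steps. Hence the coefficients of $\Psi-x_k$ are smooth functions of the $d$-jet of $g$ at $x_k$, and $\Psi(z)=x_k+z$ for the Euclidean jet. These jets are bounded because $d\le a/2$. Thus $\Psi$ is a diffeomorphism on a fixed ball $B_{2s_0}$, with uniform bounds, and $\nabla\Psi(0)\to\mathrm{Id}$. Put $G=\Psi^*g$ and
\[
\hat h=\log\big((\det G)^{-1/n}G\big),\qquad\hat u=(\det G)^{\frac a{2n}}\,u\circ\Psi .
\]
By conformal covariance, $\hat u$ solves the equation for $e^{\hat h}$ in the sense of Lemma \ref{lem:super}(i). By the Gauss lemma, the Taylor polynomial $\hat H$ of degree $d$ of $\hat h$ at $0$ belongs to $\cV_{\le d}$.

Let $z_k=\Psi^{-1}(0)$, $r=|z_k|\asymp|x_k|$ and $e=\hat h-\hat H$. We claim that, for $s\le s_0$,
\be\label{eq:taylor}
\|e(s\,\cdot)\|_{W^{2,q}(B_1)}\le C\begin{cases}s^{a/2}\min\{1,s/r\}^{1/8}&\mbox{under (H1)},\\ s^\kappa(r+s)^{\tau-\kappa}&\mbox{under (H2)}.\end{cases}
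\ee

Under (H1), the chain rule gives $|\nabla^m\hat h|\le C(1+|z-z_k|^{a/2-m})$ for $m\le d+2$. If $s\le r/2$, Taylor's formula bounds the left side of \eqref{eq:taylor} by $Cr^{a/2-d-1}s^{d+1}$. This suffices, since $d+1-\frac a2\ge\frac14$. If $s\ge r/2$, subtract from $\hat h$ its Taylor polynomial of degree $\lceil a/2\rceil-1$ at $z_k$. The difference $F$ satisfies $|\nabla^mF|\le C|z-z_k|^{a/2-m}$, and $e$ is $F$ minus its Taylor polynomial of degree $d$ at $0$. By the choice of $q$, these two terms contribute at most $Cs^{a/2}$ and $C\sum_{m\le d}r^{a/2-m}s^m\le Cs^{a/2}$.

Under (H2), we have $\tau>\kappa=d+1$, and the coefficients of $\Psi(z)-x_k-z$ are $O(r^{\tau-d})$. Hence $|\nabla^\kappa\hat h(z)|\le C(r+|z|)^{\tau-\kappa}$, and Taylor's formula gives \eqref{eq:taylor}.

Now multiply $\hat h$ by a fixed cutoff function supported in $B_{s_0}$ and equal to one near $0$. Set
\[
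h_k(y)=\hat h(\lda_ky),\qquad H_k(y)=\hat H(\lda_ky),\qquad v_k(y)=\lda_k^a\hat u(\lda_ky).
\]
Then (i) and (ii) hold. The first bound in (iii) follows from \eqref{eq:taylor} and $\hat H=O(|z|^2)$. For the second, multiply \eqref{eq:taylor} by $(\lda_k/s)^\sigma$ and take the supremum over $s\ge\lda_k$. The result is at most $C\va_k$, since $\sigma-\frac a2\ge\frac18$ and, under (H2), $\sigma>\kappa$. The region where the cutoff acts contributes $O(\lda_k^\sigma)=O(\va_k)$.

Finally, $v_k\to U$ in $L^1_{loc}$. Hence the maps
\[
(\mu,\xi)\mapsto\Big(\int\big(\mu^av_k(\xi+\mu y)-U(y)\big)\zeta_i(y)\,dy\Big)_{0\le i\le n}
\]
converge in $C^1$ near $(1,0)$ to a map with a nondegenerate zero at $(1,0)$. So they have zeros $(\mu_k,\xi_k)\to(1,0)$. Replace $v_k$ and $h_k$ by $\mu_k^av_k(\xi_k+\mu_ky)$ and $h_k(\xi_k+\mu_ky)$. This gives (iv). It preserves (i)--(iii), because $\|H_k(\xi_k+\mu_k\,\cdot)-H_k\|_{X_\sigma}=o(1)\|H_k\|_{X_\sigma}$.
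\end{proof}

\section{Details of the proof of Proposition \ref{prop:H}}\label{sec:4}

We use Lemma \ref{lem:normal} and drop the index $k$. Put
\[
\eta=\|h\|_{X_\sigma},\qquad\Phi=U+\phi_h,\qquad w=v-\Phi,\qquad b=\lda^a\inf_{B_\rho(x_k)}u .
\]
Proposition \ref{prop:form}, Lemma \ref{lem:normal}(iii) and the continuity of $I$ give
\be\label{eq:coer}
I(h)\ge c\eta^2-C\va^2 .
\ee
By \eqref{eq:phi}, applied with $\beta=\frac14$ and with $\beta=\sigma$,
\be\label{eq:two}
[h]_{2,j}+2^{j(n-2)}[\phi_h]_{2,j}\le C\min\{(2^j\lda)^{1/4},\,2^{j\sigma}\eta\}.
\ee
Since $\lda R=\rho\to0$, this is $o(1)$ whenever $A_j$ meets $B_R$. In particular, $\frac12U\le\Phi\le2U$ in $B_R$.

The ball $B_R$ corresponds to a subset of $B_{2\rho}(x_k)$ which contains $B_{\rho/2}(x_k)$. Using Lemma \ref{lem:super}(ii), we get
\be\label{eq:outer}
\fint_{B_R}w\ge cb-CR^{2-n},\qquad\Big(R^{-n}\int_{B_R\setminus B_{R/4}}|w|^{q'}\Big)^{1/q'}\le C(b+R^{2-n}).
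\ee
We measure $w$ by the finite quantity
\[
\|w\|_*=\sup_j\Big(2^{-jn}\int_{A_j\cap B_R}|w|^{q'}\Big)^{1/q'},
\]
so that $|\int wF|\le C\|w\|_*\|F\|_Y$ for $F$ supported in $\bar B_R$.

\medskip\noindent\emph{Step 1. The equation for $w$.} Let
\[
\cE=L_{e^h}\Phi+f(\Phi),\qquad\cN=f(v)-f(\Phi)-f'(\Phi)w .
\]
By convexity, $\cN\ge0$. The terms of $\cE$ of order zero and one in $h$ vanish. Apply \eqref{eq:exp} on each rescaled $A_j$ which meets $B_R$. By \eqref{eq:two},
\be\label{eq:res}
[\cE-\cE_2(h)]_{0,j}\le o(1)\,\eta^2\,2^{j(2\sigma-n)},\qquad\mbox{and hence}\qquad\int_{B_R}|\cE|U\le C\eta^2 .
\ee
Let $\psi\in X_{2-n}$ be supported in $\bar B_R$, and put $\mathcal P=L_{e^h}-\Delta+f'(\Phi)-f'(U)$. Lemma \ref{lem:normal}(ii) gives $\int w\cL\psi=\int(\cN+\cE)\psi+\int w\mathcal P\psi$. By \eqref{eq:two},
\[
\|\mathcal P\psi\|_Y\le C\sum_{2^j\le2R}(2^j\lda)^{1/4}\|\psi\|_{X_{2-n}}\le C\rho^{1/4}\|\psi\|_{X_{2-n}} .
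\]
Therefore
\be\label{eq:id}
\int w\cL\psi=\int(\cN+\cE)\psi+o(1)\|w\|_*\|\psi\|_{X_{2-n}} .
\ee

\medskip\noindent\emph{Step 2. An estimate by duality.} Let $\mathfrak m=\int_{B_{R/2}}\cN U$. We claim that
\be\label{eq:dual}
\|w\|_*\le C(\mathfrak m+\eta^2+b+R^{2-n}).
\ee
Let $F$ be supported in $\bar B_{R/4}$, with $\|F\|_Y\le1$. By Lemma \ref{lem:lin}, solve $\cL\psi=F-\sum_i(\int FZ_i)\zeta_i$ with $\|\psi\|_{X_{2-n}}\le C$. Let $\chi$ be a standard cutoff function equal to one on $B_{R/4}$ and supported in $B_{R/2}$. Then $\cL(\chi\psi)-\cL\psi$ is supported in $B_{R/2}\setminus B_{R/4}$ and is bounded in $Y$.

Recall that $\int w\zeta_i=0$. Using \eqref{eq:id} for $\chi\psi$, together with \eqref{eq:outer} and \eqref{eq:res}, we obtain
\[
\Big|\int wF\Big|\le C(\mathfrak m+\eta^2+b+R^{2-n})+o(1)\|w\|_* .
\]
The supremum over $F$ controls $w$ in $B_{R/4}$, and \eqref{eq:outer} controls it in $B_R\setminus B_{R/4}$. This proves \eqref{eq:dual}.

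\medskip\noindent\emph{Step 3. A test function with a sign.} Let $\Theta(s)=1-\frac n2s^{n-2}+\frac{n-2}2s^n$ for $0\le s\le1$, and $\Theta(s)=0$ for $s\ge1$. This function decreases on $[0,1]$, and $\Theta(1)=\Theta'(1)=0$. Put
\[
\psi_0(y)=\Theta(|y|/R)Z_0(y).
\]
Then $\psi_0$ is bounded in $X_{2-n}$. It is nonnegative outside $B_1$, and $\psi_0\ge cU$ in $B_{R/2}\setminus B_2$.

We have $\Delta\big(|y|^{2-n}\Theta(|y|/R)\big)=n(n-2)R^{-n}$ for $0<|y|<R$. Also $\cL Z_0=0$, and $Z_0=a|y|^{2-n}+O(|y|^{-n})$ with the corresponding gradient estimate. It follows that
\[
\cL\psi_0=\big(-an(n-2)R^{-n}+F_0\big)1_{B_R},\qquad|F_0|\le CR^{2-n}|y|^{-1}(1+|y|)^{-3}.
\]
In particular $\|F_01_{B_R}\|_Y\le C/R$. By \eqref{eq:res}, $\int\cE\psi_0=I(h)+o(\eta^2)$. Thus \eqref{eq:id} becomes
\[
an(n-2)|B_1|\fint_{B_R}w+\int\cN\psi_0+I(h)=o(1)(\|w\|_*+\eta^2).
\]
By \eqref{eq:coer}, \eqref{eq:outer} and $\cN\ge0$, this implies
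\be\label{eq:sign}
b+\mathfrak m+\eta^2\le C\Big(R^{2-n}+\va^2+\int_{B_2}\cN\Big)+o(1)\|w\|_* .
\ee

\medskip\noindent\emph{Step 4. Conclusion.} On $S=B_2\cap\{v\le2M\}$ we have $\cN\le Cw^2$. The function $w1_S$ is bounded and tends to zero in $L^1$. Hence
\[
\int_S\cN\le C\|w\|_{L^{q'}(B_2)}\|w\|_{L^q(S)}=o(1)\|w\|_* .
\]
On $B_2\setminus S$ we have $\cN\le Cv^p$. By Lemma \ref{lem:normal}(i), $\int_{B_2\setminus S}\cN\le C\int_{B_3\cap\{u_k>M\}}u_k^p$. Insert these bounds in \eqref{eq:sign}, and absorb $o(1)\|w\|_*$ by means of \eqref{eq:dual}. This proves \eqref{eq:H}.\qed

\section{The lower bound at a non-removable singularity}\label{sec:5}

Let $W(t,\theta)=e^{-at}u(e^{-t}\theta)$, and let $\bar W(t)$ be its average over $\theta\in\Sp$. By Theorem \ref{thm:upper}, $W$ is bounded for large $t$. The Harnack inequality, interior estimates and \eqref{eq:quarter} give
\be\label{eq:harn}
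W\asymp\bar W,\qquad|\nabla W|+|\nabla^2W|\le CW,
\ee
\be\label{eq:cyl}
W_{tt}+\Delta_\theta W-a^2W+f(W)=O(e^{-t/4})W .
\ee
Consequently
\be\label{eq:ode}
\bar W''=(a^2+\beta(t))\bar W,\qquad|\beta|\le C(\bar W^{p-1}+e^{-t/4}).
\ee
By \eqref{eq:cyl}, the Pohozaev integral
\[
\mathsf P(t)=\fint_{\Sp}\big(W_t^2-|\nabla_\theta W|^2-a^2W^2+(n-2)^2W^{p+1}\big)
\]
satisfies $\mathsf P'(t)=O(e^{-t/4})$. For a Fowler solution of the flat equation it is a negative constant.

\begin{lem}\label{lem:tower}
Suppose that $u$ is unbounded near $0$ and $\liminf_{x\to0}|x|^au(x)=0$. Then there is a sequence $\lda_i\downarrow0$ with the following properties, where $\theta_i=(\lda_{i+1}/\lda_i)^a$.
\begin{itemize}
\item[(i)] $u(x)\asymp\lda_i^{-a}+\lda_{i+1}^a|x|^{2-n}$ for $\lda_{i+1}\le|x|\le\lda_i$.
\item[(ii)] $\theta_i\le C\lda_i^{1/4}$.
\item[(iii)] Every subsequence of $\lda_i^au(\lda_i\,\cdot)$ has a further subsequence which converges to a bubble in $L^1_{loc}(\R^n)$.
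\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:harn}, $\mathsf P$ tends to zero along a sequence. Hence $|\mathsf P(t)|\le Ce^{-t/4}$. Any nonzero limit of translates $W(t_k+\cdot\,,\cdot)$ with $t_k\to\infty$ corresponds to a solution of the flat equation in $\R^n\setminus\{0\}$ with vanishing Pohozaev integral. By \cite{CGS}, it is a bubble.

Suppose that $t_k\to\infty$, $\bar W(t_k)\to0$ and $\bar W'(t_k)=0$. A subsequence of $W(t_k+\cdot\,,\cdot)/\bar W(t_k)$ converges in $C^1_{loc}$. The limit corresponds to a positive harmonic function in $\R^n\setminus\{0\}$, so it equals $\cosh at$ by B\^ocher's theorem. Therefore $\mathsf P(t_k)/\bar W(t_k)^2\to-a^2$. It follows that, for small $\epsilon_0$ and large $T$,
\be\label{eq:neck}
\bar W(t)^2\le Ce^{-t/4}\qquad\mbox{if }t\ge T,\quad\bar W(t)\le\epsilon_0,\quad\bar W'(t)=0 .
\ee

Let $(s,s')$ be a component of $\{t>T:\bar W(t)<\epsilon_0\}$. After decreasing $\epsilon_0$ and increasing $T$, we have $\bar W''\ge\frac{a^2}4\bar W$ there. The maximum principle gives $\bar W\le\epsilon_0(e^{-a(t-s)/2}+e^{-a(s'-t)/2})$. Hence we may also assume that $\int_s^{s'}|\beta|\le\frac a4$.

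If $s'=\infty$, then $\beta$ is integrable, and \eqref{eq:ode} has solutions asymptotic to $e^{\pm at}$. Thus $\bar W=O(e^{-at})$ and $u$ is bounded, contrary to our assumption. So there are infinitely many components, and all are bounded. Discard the one starting at $T$, if there is one. Each of the others contains a minimum point, where $\bar W\le\epsilon_0/2$ by \eqref{eq:neck} if $T$ is large. Their lengths are therefore bounded below, and we can list them in increasing order as $(s_i,s_i')$.

Let $m_i=\bar W(t_i)$ be the minimum on $(s_i,s_i')$. On this interval,
\[
\bar W(t)=m_i\cosh a(t-t_i)+\frac1a\int_{t_i}^t\sinh a(t-s)\,\beta(s)\bar W(s)\,ds .
\]
Hence $\varrho=\bar W/(m_i\cosh a(t-t_i))$ satisfies $|\varrho-1|\le\frac14\sup\varrho$, and so $\frac23\le\varrho\le\frac43$. Since $\bar W=\epsilon_0$ at both endpoints,
\be\label{eq:cosh}
m_i^2\asymp e^{-a(s_i'-s_i)},\qquad\bar W(t)\asymp e^{-a(t-s_i)}+e^{-a(s_i'-t)}\quad\mbox{on }[s_i,s_i'].
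\ee

The gaps $s_{i+1}-s_i'$ are bounded. Otherwise some limit of translates would have average at least $\epsilon_0$ on a half line, which is impossible for a bubble. So \eqref{eq:cosh} remains true with $s_{i+1}$ in place of $s_i'$. Put $\lda_i=e^{-s_i}$. Then (i) and (ii) follow from \eqref{eq:cosh} and \eqref{eq:neck}. Statement (iii) follows from $\bar W(s_i)=\epsilon_0$ and $u\le C|x|^{-a}$.
\end{proof}

\begin{prop}\label{prop:lower}
If $u$ is unbounded near $0$, then $\liminf_{x\to0}|x|^au(x)>0$.
\end{prop}

\begin{proof}
Otherwise Lemma \ref{lem:tower} applies. Since $\theta_i\to0$, the sequence $\lda_i$ decays faster than any geometric sequence. By (ii), so does $\theta_i$. Hence there is a subsequence of indices along which
\be\label{eq:drop}
\theta_i/\theta_{i-1}\to0 .
\ee
By (iii), we may assume that $\lda_i^au(\lda_iy)\to\mu^{-a}U((y-\xi)/\mu)$ along it. Choose $0\ne\xi_i\to\xi$. We apply Proposition \ref{prop:H} with centers $\lda_i\xi_i$, scales $\mu\lda_i$ and radii $\lda_{i-1}/2$.

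By (i), $u\ge c\lda_{i-1}^{-a}$ in $B_{\lda_{i-1}}$. So the left side of \eqref{eq:H} is at least $c\theta_{i-1}$. The first term on the right is $O(\theta_{i-1}^2)$. Under either hypothesis, the second is $O(\lda_i^a)=O(\lda_{i-1}^a\theta_{i-1})$.

For the third term, take $M$ large. By (i) and Theorem \ref{thm:upper}, we have $u\le C\min\{|x|^{-a},\lda_{i+1}^a|x|^{2-n}\}$ on the set corresponding to $B_3\cap\{u_i>M\}$. Thus the third term is at most
\[
C\lda_i^{-a}\int_{\R^n}\min\{|x|^{-a},\lda_{i+1}^a|x|^{2-n}\}^p\,dx\le C\theta_i .
\]
Altogether, $\theta_{i-1}\le C\theta_i+o(\theta_{i-1})$. This contradicts \eqref{eq:drop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
If $u$ is bounded near $0$, it is a weak solution across $0$. It is H\"older continuous by the De Giorgi--Nash--Moser theorem, and $u(0)>0$ by Lemma \ref{lem:super}.

Otherwise Theorem \ref{thm:upper}, Proposition \ref{prop:lower} and \eqref{eq:cyl} give
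\[
u\asymp|x|^{-a},\qquad-u^{-p}\Delta u=n(n-2)+O(|x|^{1/4})\qquad\mbox{as }x\to0 .
\]
By Taliaferro--Zhang \cite[Theorem 1]{TZ}, a positive $C^2$ function with these two properties equals $u_0(|x|)(1+O(|x|^\alpha))$ for some Fowler solution $u_0$ and some $\alpha>0$. See also \cite[Theorem 3]{HLT}; the same last step is used in \cite{HXZ}.
\end{proof}

\section{Construction of the examples in Theorem \ref{thm:3}}\label{sec:6}

We work near $0$ and apply the Kelvin transform at the end. Write $\tau_*=\tau_*(n,\gamma)$.

\subsection{Model perturbations}

We first record some identities on the round sphere $(\Sp,g_S)$. For a vector field $X$, let $DX$ be the trace-free part of the Lie derivative of $g_S$ along $X$. Let $\Delta_H\ge0$ be the Hodge Laplacian. The standard commutation formulas read
\begin{align}
\nabla^*\nabla DX&=D\Delta_HX-2(n-1)DX,\nonumber\\
\dv DX&=-\Delta_HX+2(n-2)X+\tfrac{n-3}{n-1}\nabla\dv X .\label{eq:comm}
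\end{align}
Hence the self-adjoint operator $\mathcal AE=\nabla^*\nabla E+2E+D\dv E$ on trace-free symmetric tensors satisfies
\be\label{eq:A}
\mathcal A\,DX=\tfrac{n-3}{n-1}D\nabla\dv X .
\ee
Regard such a tensor $E$ as a matrix function on $\R^n\setminus\{0\}$, homogeneous of degree zero, with $E(y)y=0$. For $h=\varphi(r)E$ with $r=|y|$, we have $\pa_i\pa_jh_{ij}=r^{-2}\varphi\dv\dv E$ and
\be\label{eq:sph}
-4\int_{\Sp}R_2(h)(r\theta)\,d\theta=\varphi'(r)^2\langle E,E\rangle+r^{-2}\varphi(r)^2\langle\mathcal AE,E\rangle .
\ee
Here $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\Sp)$. The divergence term in $R_2$ has zero mean on spheres because $h(y)y=0$. The corresponding bilinear formula holds for sums of such tensors.

Call a smooth trace-free $h$ \emph{admissible} if $h(y)y=0$ and $\pa_i\pa_jh_{ij}=0$. This property is preserved under multiplication by radial functions. For admissible $h$ we have $\Delta_{e^h}U=\Delta U$, the curvature $R_{e^h}$ has no linear term, and $\phi_h=0$. Put
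\[
I_j(h)=-c(n)\int R_2(h)UZ_j,\qquad\mbox{so that }I_0(h)=I(h).
\]
We now choose an isometry $\iota$ and a family of $\iota$-invariant admissible tensors $h_t$, $t\in\R^J$. Here $J$ is the set of $j$ for which $Z_j$ is $\iota$-invariant; the other $Z_j$ will be odd under $\iota$.

\medskip\noindent\emph{The case $\gamma=0$.} Let $\iota y=-y$, so that $J=\{0\}$. The field $X=y_3^2(y_1\pa_2-y_2\pa_1)$ on $\Sp$ is $\iota$-invariant and divergence free, and $DX\ne0$. Take $0\ne\varphi\in C_c^\infty((\frac14,\frac12))$, and put $h_t=t_0\varphi(|y|)DX$. By \eqref{eq:comm}, $h_t$ is admissible. Since $Z_0<0$ in $B_1$, \eqref{eq:A} and \eqref{eq:sph} give $I_0(h_t)=-ct_0^2$ with $c>0$. In this case we set $\kappa=0$ for the rest of the section.

\medskip\noindent\emph{The case $\gamma>0$, $n\ge30$.} Let $\iota(y_1,y')=(y_1,-y')$, so that $J=\{0,1\}$. Let $E_{ij}=\mathsf W_{ikjl}y_ky_l\in\cV_2$, where $\mathsf W\ne0$ is an algebraic Weyl tensor on the space $\R^{n-1}$ of the variables $y'$. Put
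\[
h_t=\big(t_0P(|y|^2)+t_1y_1\big)E,\qquad\deg P\le\tfrac\kappa2-1 .
\]
These tensors are admissible and divergence free, so $R_2(h_t)=-\frac14|\nabla h_t|^2$. By parity in $y_1$,
\[
I_0(h_t)=t_0^2I(PE)+t_1^2I(y_1E),\qquad I_1(h_t)=t_0t_1\,\mathfrak l(P).
\]
Here $\mathfrak l$ is linear, and $\mathfrak l(1)=\frac{c(n)}2\int y_1|\nabla E|^2U\pa_1U\ne0$. By Proposition \ref{prop:form}, the open set of $P$ with $I(PE)<0$ is nonempty. We choose $P$ in it with $\mathfrak l(P)\ne0$.

\medskip
In both cases $2\kappa<a$, and $|\nabla^mh_t|\le C_m(1+|y|)^{\kappa-m}$ for bounded $t$. Moreover, $\int f'(U)Z_0=-\int\Delta Z_0>0$ and $\int f'(U)Z_1=0$. Hence the map
\[
\mathcal F(t)=\Big(I_j(h_t)+\int f'(U)Z_j\Big)_{j\in J}
\]
has a nondegenerate zero. Fix a small closed ball $\mathcal T$ centered at this zero and containing no other.

\subsection{Inserting one bubble}

Let $B$ be a ball centered at $0$. Let $g$ be a smooth metric on $\bar B$ which is Euclidean near $0$ and has $\det g=1$. Let $u$ be a smooth solution of \eqref{eq:Y} on $\bar B$. Assume that $g$ and $u$ are $\iota$-invariant, that $-L_g$ is coercive on $H^1_0(B)$, and that $L_g+f'(u)$ has trivial kernel in $H_0^1(B)$.

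For small $\lda>0$, put
\[
r=\lda^{\frac a{a+\gamma}},\qquad\va=(u(0)\lda^a)^{1/2},\qquad x_\lda=\begin{cases}0,&\gamma=0,\\ re_1,&\gamma>0.\end{cases}
\]
Let $\chi_0$ be a cutoff function equal to one on $[0,\frac12]$ and zero on $[\frac34,\infty)$. For $t\in\mathcal T$, let
\[
\mathsf h(x)=\va\,\chi_0\Big(\frac{|x-x_\lda|}r\Big)h_t\Big(\frac{x-x_\lda}\lda\Big),\qquad U_\lda(x)=\lda^{-a}U\Big(\frac{x-x_\lda}\lda\Big).
\]
The tensor $\mathsf h$ is supported in $\{r/4\le|x|\le2r\}$. If $\gamma=0$, then $r=\lda$; if $\gamma>0$, then $h_t$ is a polynomial of degree at most $\kappa$. In either case
\be\label{eq:flat}
|\nabla^m\mathsf h|\le C_m\va(r/\lda)^\kappa r^{-m}=C_m\,u(0)^{1/2}r^{\tau_*-m}\qquad\mbox{for all }m\ge0,
\ee
with $C_m$ independent of $g$, $u$, $\lda$ and $t$. Let $g_{\lda,t}$ be equal to $e^{\mathsf h}$ on $B_{2r}$ and to $g$ elsewhere.

\begin{prop}\label{prop:glue}
For every small $\lda$ there are $t\in\mathcal T$ and a smooth $\iota$-invariant solution $u_\lda$ of \eqref{eq:Y} for $g_{\lda,t}$ in $B$ such that, as $\lda\to0$,
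\be\label{eq:point}
|u_\lda-u-U_\lda|\le o(1)(\lda+|x-x_\lda|)^{-a}
\ee
uniformly on compact subsets of $B$. If $\gamma>a$, then also $u_\lda(0)\to u(0)$.
\end{prop}

\begin{proof}
All estimates below are uniform in $t\in\mathcal T$, and the constants may depend on $g$ and $u$. By \eqref{eq:flat}, $g_{\lda,t}\to g$ in $W^{2,q}$. The implicit function theorem gives an $\iota$-invariant solution $\tilde u$ for $g_{\lda,t}$ with the boundary values of $u$. It depends continuously on $t$, and $\tilde u\to u$ uniformly.

Let $\chi(x)$ be a fixed radial cutoff function, equal to one near $0$ and supported where $g$ is Euclidean. We pass to the variable $y=(x-x_\lda)/\lda$. Let $\Omega$ and $\hat g$ be the rescaled ball and metric, and put
\[
b=\lda^a\tilde u,\qquad\Phi=b+\chi U,\qquad\cE=L_{\hat g}\Phi+f(\Phi),\qquad\mathcal M=-L_{\hat g}-f'(\Phi).
\]
We use the scale invariant norm $\|\psi\|=\|\nabla\psi\|_{L^2}$ on $H^1_0(\Omega)$, and its dual norm on $H^{-1}$.

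\medskip\noindent\emph{Step 1. The errors.} We claim that, for $j\in J$,
\be\label{eq:err}
\|\cE\|_{H^{-1}}=o(\va),\qquad\|\mathcal M(\chi Z_j)\|_{H^{-1}}\le C\va,\qquad\int\cE\chi Z_j=\va^2(\mathcal F_j(t)+o(1)).
\ee
By admissibility,
\[
\cE=\big[f(\Phi)-f(b)-f(\chi U)\big]+\big[\Delta(\chi U)+f(\chi U)\big]-c(n)R_{\hat g}\chi U .
\]

The first bracket and $(f'(\Phi)-f'(\chi U))\chi Z_j$ are both bounded by
\[
C\min\{b,U\}\max\{b,U\}^{p-1}\le C\begin{cases}\lda^aU^{p-1},&|y|\le\lda^{-1/2},\\ \lda^2U,&\lda^{-1/2}\le|y|\le C/\lda .\end{cases}
\]
The $L^{\frac{2n}{n+2}}$ norm of this function is $O((\lda^a+\lda^{1+a/2})|\ln\lda|)=o(\va)$. Its integral against $U$ over $|y|\ge\lda^{-1/2}$ is $O((\lda^{2a}+\lda^{1+a})|\ln\lda|)=o(\va^2)$. By dominated convergence in $|y|\le\lda^{-1/2}$, the first bracket contributes $\va^2(\int f'(U)Z_j+o(1))$ to $\int\cE\chi Z_j$.

The second bracket and $(\Delta+f'(\chi U))(\chi Z_j)$ are $O(\lda^n)$ and are supported where $|y|\asymp1/\lda$. Their norms are $O(\lda^a)$, and their integrals against $U$ are $O(\lda^{2a})$.

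On the support of $\mathsf h$ we have $\va(1+|y|)^\kappa=o(1)$. Hence
\[
|(L_{\hat g}-\Delta)(\chi Z_j)|\le C\va(1+|y|)^{\kappa-n},\qquad|R_{\hat g}\chi U|\le C\va^2(1+|y|)^{2\kappa-n},
\]
and $\va^{-2}R_{\hat g}\to R_2(h_t)$ locally uniformly. Both weights belong to $L^{\frac{2n}{n+2}}(\R^n)$, because $2\kappa<a$. Another use of dominated convergence completes the proof of \eqref{eq:err}.

\medskip\noindent\emph{Step 2. The reduction.} Let $\mathcal H$ be the space of $\iota$-invariant $\psi\in H_0^1(\Omega)$ with $\int\psi\zeta_j=0$ for $j\in J$. Consider the map
\[
(\psi,c)\longmapsto\mathcal M\psi-\sum_{j\in J}c_j\zeta_j
\]
from $\mathcal H\times\R^J$ to the $\iota$-invariant part of $H^{-1}$. It has index zero. We claim that it has a uniformly bounded inverse for small $\lda$.

If not, there is a sequence $\lda\to0$ with $\|\psi\|+|c|=1$ and with images tending to zero. Testing with $\chi Z_j$ gives $c\to0$. Any weak limit of $\psi$ lies in the kernel of $\cL$ and is orthogonal to all the $\zeta_i$, so it vanishes. In the variable $x$, any weak limit of $\lda^{-a}\psi$ lies in the Dirichlet kernel of $L_g+f'(u)$, so it vanishes too. Hence $\int f'(\Phi)\psi^2\le C\int(b^{p-1}+U^{p-1})\psi^2\to0$. As $-L_{\hat g}$ is uniformly coercive, $\|\psi\|\to0$, a contradiction.

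Put $\cN(\psi)=f(\Phi+\psi)-f(\Phi)-f'(\Phi)\psi$. On the ball $\|\psi\|\le s\le1$, this map into $H^{-1}$ has Lipschitz constant $O(s^{\min\{1,p-1\}})$. The contraction principle gives $\psi\in\mathcal H$ and $c\in\R^J$, continuous in $t$, such that
\[
\mathcal M\psi=\cE+\cN(\psi)+\sum_{j\in J}c_j\zeta_j,\qquad\|\psi\|=o(\va).
\]
We have $|\chi Z_j|\le C\Phi$ and $|\cN(\psi)|\Phi\le C(\Phi^{p-1}\psi^2+|\psi|^{p+1})$. Testing with $\chi Z_j$ and using \eqref{eq:err}, we find
\[
-c_j=\int\cE\chi Z_j+O(\|\psi\|^2+\va\|\psi\|)=\va^2(\mathcal F_j(t)+o(1)).
\]
By degree theory, $c=0$ for some $t\in\mathcal T$. Then $u_\lda=\lda^{-a}(\Phi+\psi)$ is a weak solution of $-L_{g_{\lda,t}}u_\lda=f(u_\lda)$ with positive boundary values. Standard regularity theory for the critical equation and the maximum principle show that it is smooth and positive.

\medskip\noindent\emph{Step 3. Pointwise bounds.} Let $x$ lie in a compact subset of $B$. Put $s=\vartheta(\lda+|x-x_\lda|)$, where $\vartheta>0$ is small and fixed, and rescale $B_s(x)$ to the unit ball. The rescaled metrics are bounded in $C^2$ by \eqref{eq:flat}. The rescaled $\Phi$ is bounded, and the rescaled $\psi$ tends to zero in $L^{p+1}$.

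So the rescaled solution satisfies a linear equation whose potential is the sum of a bounded function and a function which is small in $L^{n/2}$. By elliptic estimates it is bounded in $C^1(B_{1/2})$, as is the rescaled $\Phi$. Hence the rescaled $\psi$ tends to zero uniformly in $B_{1/2}$. This proves \eqref{eq:point}.

Finally, let $\gamma>a$, so that $\lda=o(r^2)$. In $B_{r/4}$ the metric is Euclidean, and $z=u_\lda-\tilde u$ satisfies $|\Delta z|\le Cr^{-2}|z|$ by \eqref{eq:point}. Therefore
\[
|z(0)|\le Cr^{-a}\|z\|_{L^{p+1}(B_{r/4})}\le Cr^{-a}\big((\lda/r)^a+\lda^{a/2}\big)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Start with the Euclidean metric $g^0$ and $u^0=U$ on $B_3$, and put $r_0=1$. Suppose that $(g^{i-1},u^{i-1})$ has been constructed on a ball of radius greater than $2$. Dirichlet eigenvalues are strictly monotone in the radius. So, after shrinking the ball slightly, the linearized operator has trivial kernel.

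Proposition \ref{prop:glue} then gives a new pair $(g^i,u^i)$, with parameters $\lda_i$, $r_i$, $x_i$. We take $\lda_i$ so small that $-L_{g^i}$ is still coercive, that $r_i\le10^{-i}r_{i-1}$, and that
\[
|u^i-u^{i-1}-U_{\lda_i}|\le2^{-i}(\lda_i+|x-x_i|)^{-a}\qquad\mbox{in }\bar B_2 .
\]
If $\gamma\le a$, we also require $u^{i-1}(0)^{1/2}\le\omega(1/|x|)$ for $0<|x|\le2r_i$. If $\gamma>a$, we require instead $u^i(0)\le u^{i-1}(0)+2^{-i}$, so that $u^i(0)\le2$.

The perturbations have disjoint supports. By \eqref{eq:flat}, the metrics converge on $B_2\setminus\{0\}$ to a smooth metric $g$ with
\[
|\nabla^m(g_{jl}-\delta_{jl})|\le C_m\,\omega(1/|x|)\,|x|^{\tau_*-m}\qquad\mbox{for }0<|x|\le1,
\]
where the factor $\omega$ is not needed if $\gamma>a$. The functions $u^i$ converge locally uniformly in $B_2\setminus\{0\}$ to a nonnegative solution $u$.

Recall that $\lda_i^a=r_i^{a+\gamma}$. Hence the functions $|x|^{a+\gamma}(\lda_i+|x-x_i|)^{-a}$ are bounded on $B_2$ uniformly in $i$, and each of them tends to zero as $x\to0$. Therefore
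\[
|x|^{a+\gamma}u(x)=\sum_i|x|^{a+\gamma}U_{\lda_i}(x)+o(1)\qquad\mbox{as }x\to0 .
\]
The $i$-th term is at most $C\min\{|x|/r_i,r_i/|x|\}^a$, and it is at least $2^{-a}$ at $x=r_ie_1$. Since $r_i/r_{i-1}\to0$, we get
\[
0=\liminf_{x\to0}|x|^{a+\gamma}u(x)<\limsup_{x\to0}|x|^{a+\gamma}u(x)<\infty .
\]
By the strong maximum principle, $u>0$. The Kelvin transform of $(g,u)$ has the required properties.
\end{proof}

\section{Details of the computation of the quadratic form}\label{sec:7}

We prove Proposition \ref{prop:form}. The splitting into spherical modes and the rational form of the correctors go back to \cite{KMS}. We may assume $n\ge10$. Put $N=n-2$ and
\[
J_m=\int_0^\infty U(r)^2r^{m+n-3}\,dr,\qquad\mbox{so that}\qquad\frac{J_{m+2}}{J_m}=\frac{N+m}{N-m-2}\quad\mbox{for }m+2<N.
\]
All tensors below have degree at most $N/4$. This justifies the integrations by parts.

\subsection{Reduction to matrices}

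For a polynomial $H=\sum_kr^kE_k$ with $r^kE_k\in\cV_k$, define
\[
Q(H)=\int\big(UL_2(H)U+2\phi_HL_1(H)U-\phi_H\cL\phi_H\big).
\]
After a change of variables, $Q(H(\mu\,\cdot))$ is given by the same expression with $H$ unchanged, with $U$ replaced by $\mu^{-a}U(\cdot/\mu)$ (also in $\cL$), and with $\phi_H$ replaced by $\mu^{-a}\phi_{H(\mu\cdot)}(\cdot/\mu)$. Differentiate at $\mu=1$. The terms containing the derivative of the corrector cancel by \eqref{eq:phi}, and we obtain
\[
\frac d{d\mu}\Big|_{\mu=1}Q(H(\mu\,\cdot))=2I(H).
\]
Since $H(y)y=0$, we have $L_1(H)U=-c(n)(\pa_i\pa_jH_{ij})U$ and $L_2(H)U=-c(n)R_2(H)U$. Write $S_k=Ur^{k-2}\dv\dv E_k$. By \eqref{eq:sph},
\[
I(H)=\frac{c(n)}4\sum_{k,k'}\frac{k+k'}2\,Q_{kk'},
\]
where
\be\label{eq:Q}
Q_{kk'}=J_{k+k'}\langle(kk'+\mathcal A)E_k,E_{k'}\rangle+4c(n)\int S_{k'}\cL^{-1}S_k .
\ee

Every trace-free tensor on $\Sp$ is an orthogonal sum of a divergence free tensor, a tensor $DX$ with $\dv X=0$, and tensors $D\nabla Y$, where $Y$ is a spherical harmonic of degree $\ell\ge2$. The operator $\mathcal A$ preserves these three types. It is positive on the first and vanishes on the second by \eqref{eq:A}. The first two types are annihilated by $\dv\dv$. Hence we may treat them separately from the third. Odd and even degrees are orthogonal by parity.

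\subsection{The part with vanishing double divergence}

Let $H\in\cV_2$. Differentiating $H(y)y=0$ gives $y\cdot\dv H=0$ and $(\Delta H)y+2\dv H=0$. So the constant symmetric matrix $\Delta H$ is also skew, and $\Delta H=0$, $\dv H=0$. Hence $\mathcal A=2n$ on the restrictions of $\cV_2$ to the sphere.

Split off the components in this space, and diagonalize the form $\langle\mathcal A\,\cdot,\cdot\rangle$ on the span of the remaining ones. We are left with the matrices
\[
\Big(\frac{k+k'}2\,(kk'+\mu)J_{k+k'}\Big)_{k,k'},
\]
where either $\mu\ge0$ and the index set is $\{3,5\}$ or $\{4,6\}$, or $\mu=2n$ and the index set is $\{2,4,6\}$. Indices greater than $d$ are to be deleted. The diagonal entries are positive, which settles the case $d\le3$. If $d\ge4$, then $18\le n\le51$.

Consider an index set $\{k,k+2\}$ with $k\ge3$. We have $(k^2+\mu)((k+2)^2+\mu)\ge(k(k+2)+\mu)^2$. Also, for $n\le51$,
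\[
\frac{J_{2k}J_{2k+4}}{J_{2k+2}^2}=\Big(1+\frac2{N+2k}\Big)\Big(1+\frac2{N-2k-4}\Big)>1+\frac4{N-2}>\frac{(k+1)^2}{k(k+2)} .
\]
So the determinant is positive.

For the index set $\{2,4,6\}$ and $n\ge18$, the matrix is $2J_8$ times
\[
\begin{pmatrix}
\frac{2(n-8)(n-10)}{n+4}&3(n-10)&4(n+6)\\[1mm]
3(n-10)&4(n+8)&\frac{5(n+6)(n+12)}{n-12}\\[1mm]
4(n+6)&\frac{5(n+6)(n+12)}{n-12}&\frac{6(n+6)(n+8)(n+18)}{(n-12)(n-14)}
\end{pmatrix}.
\]
Its leading principal minors of order two and three are
\[
-\frac{(n-10)(n^2-54n+152)}{n+4},\qquad-\frac{768(n-2)(n-3)(n+6)(n^2-34n+144)}{(n+4)(n-12)^2(n-14)} .
\]
The first is positive for $18\le n\le51$ and negative for $n\ge52$. The second is positive for $18\le n\le29$ and negative for $n\ge30$. This gives the required positivity on this part. It also proves the second assertion of Proposition \ref{prop:form}.

\subsection{The scalar part}

Let $Y$ be a spherical harmonic of degree $\ell\ge2$, and put $\Lambda=\ell(\ell+N)$. Let $E$ be a multiple of $D\nabla Y$ with $\langle E,E\rangle=1$. By \eqref{eq:comm} and \eqref{eq:A}, $\dv\dv E$ is a multiple of $Y$, and
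\[
\mathcal AE=-\frac{N-1}{N+1}\Lambda E,\qquad\|\dv\dv E\|_{L^2}^2=\frac N{N+1}\Lambda(\Lambda-N-1).
\]
Orthogonal harmonics do not interact in \eqref{eq:Q}. Since $r^{k-2}\dv\dv E_k$ is a polynomial, $E$ can occur in $E_k$ only if $k-\ell-2$ is even and nonnegative. As $d\le6$, we need only consider $k=\ell+2$ for $\ell=2,3,4$, and the index set $\{4,6\}$ for $\ell=2$.

With $s=r^2$, a direct calculation gives
\[
\cL\Big(\frac U{1+s}\,s^jr^\ell Y\Big)=\frac U{(1+s)^2}\Big(2(n-2j)(\ell+j-1)s^j-2j(2j+2\ell+N)s^{j-1}\Big)r^\ell Y .
\]
Hence $\cL^{-1}(Ur^{k-2}Y)=\frac U{1+s}\sum_jc_js^jr^\ell Y$, where the $c_j$ solve a triangular system. For $k=\ell+2$, put $\Gamma_\ell=(\ell^2+3\ell+4)N+4(\ell+1)$. Then
\[
c_2=\frac1{2(N-2)(\ell+1)},\quad c_1=\frac{(\ell+2)N+2}{N(N-2)\ell(\ell+1)},\quad c_0=\frac{\Gamma_\ell}{2N(N-2)\ell(\ell^2-1)} .
\]
For $\ell=2$ and $k=6$,
\[
(c_3,c_2,c_1,c_0)=\frac{\big(3N(N-2),\,N(11N-2),\,(N+2)(17N+16),\,(N+6)(17N+16)\big)}{24N(N-2)(N-4)} .
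\]

We have $\int_0^\infty\frac{U^2}{1+r^2}r^{m+n-3}dr=\frac{N-m}{2N}J_m$. With $m_j=k'+\ell+2j$, formula \eqref{eq:Q} for $E_k=E_{k'}=E$ therefore becomes
\[
Q_{kk'}=\Big(kk'-\frac{N-1}{N+1}\Lambda\Big)J_{k+k'}+\frac{N\Lambda(\Lambda-N-1)}{2(N+1)^2}\sum_jc_j(N-m_j)J_{m_j} .
\]
Substituting the $c_j$, we find for $k=\ell+2$ and $\ell=2,3,4$ that
\[
Q_{kk}=\frac{(N-1)\Gamma_\ell^2}{(\ell+1)(N+1)^2(N-2)(N+2\ell+2)}\,J_{2k}>0 .
\]
For $\ell=2$, with $K=\frac{4(N-1)}{3(N+1)^2(N-2)}$, we find
\begin{gather*}
Q_{44}=K\frac{(7N+6)^2}{N+6}J_8,\qquad Q_{46}=K\frac{(7N+6)(17N+16)}{N+8}J_{10},\\
Q_{66}=K\frac{(17N+16)^2(N^2+3N-30)}{(N-4)(N+8)(N+10)}J_{12}.
\end{gather*}
The index set $\{4,6\}$ occurs only for $24\le N\le27$. In that range
\[
\frac{Q_{44}Q_{66}}{Q_{46}^2}=1+\frac{3(N-2)^2}{(N+6)(N-4)(N-12)}>\frac{25}{24},
\]
that is, $(4Q_{44})(6Q_{66})>(5Q_{46})^2$. So this block is positive definite as well, and Proposition \ref{prop:form} is proved.\qed

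\end{document}
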